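\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Curl}{\operatorname{Curl}}
\newcommand{\bh}{\mathbf{h}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\begin{document}

\title[Grain boundaries obey the Read--Shockley law]{Grain boundaries obey the Read--Shockley law in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We consider a basic question in the theory of dislocations: can any arrangement of dislocations join two crystal grains more cheaply than the walls of Read and Shockley? In two dimensions Lauteri and Luckhaus showed that, up to a constant factor, none can. We prove this in three and all higher dimensions.

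The model is geometrically nonlinear, and no assumption is made on the shape or the separation of the dislocations. It is shown that the energy $\Gamma$-converges to a surface energy on piecewise constant rotation fields. Its density is bounded above and below by multiples of $\theta|\log\theta|$ for small misorientations $\theta$, uniformly in the axis of rotation and the normal of the boundary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It has been known since the work of Read and Shockley \cite{RS} that a regular array of dislocations, separating two grains whose orientations differ by a small angle $\theta$, stores an energy of order $\theta|\log\theta|$ per unit area. Their computation uses linear elasticity and takes the positions of the dislocations as given. Lauteri and Luckhaus \cite{LL16} proved the matching lower bound among all configurations, for a nonlinear model in the plane. Building on this, Fortuna, Garroni and Spadaro \cite{FGS} showed that the planar model $\Gamma$-converges to an interfacial energy with this growth. These are the two results closest to ours. More recently, semi-coherent interfaces in the plane were studied in \cite{CS}, and sharp-interface energies for polycrystals were approximated by phase fields in \cite{CCGM}.

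In three dimensions, Giuliani and Theil \cite{GT} computed the energy of a prescribed wall in a harmonic lattice model. Line-tension energies were derived in \cite{CGO,CGM} for dilute dislocations. To our knowledge, neither the lower bound for arbitrary configurations nor the $\Gamma$-limit was known. There are two obstacles to extending the planar arguments. Dislocation lines form networks, which cannot be enclosed in disjoint small balls. Moreover, one cannot simply restrict to planar sections, because nearly isometric maps from $\R^2$ to $\R^3$ are not rigid. Rigidity estimates for incompatible fields \cite{MSZ,LL17,CG} are available in every dimension, but they yield only a bound of order $\theta$.

In this article we settle both questions for all $n\ge2$. We use the $n$-dimensional version of the model of \cite{LL16,FGS},
\[
E_\eps=\frac1\eps\int_\Omega W(\beta)\,dx+\frac1\eps\,|B_\eps(S)\cap\Omega| .
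\]
Here $W$ is comparable to $\dist^2(\cdot,SO(n))$ and $S$ is an arbitrary closed set, the core. Outside $S$ the strain $\beta$ is curl-free and its Burgers vectors lie in a lattice $\eps\LL$. Our main result, Theorem \ref{thm:main}, states that $E_\eps$ $\Gamma$-converges to $\int_{J_R}\Phi(R^-,R^+,\nu)\,d\HH$, defined on rotation fields $R$ that vary only by jumps, and that
\begin{equation}\label{eq:RS}
c\,\theta\log(e+1/\theta)\le\Phi(R^-,R^+,\nu)\le C\,\theta\log(e+1/\theta),\qquad \theta=|R^+-R^-|.
\end{equation}
In particular, tilt, twist and mixed boundaries in $\R^3$ all follow the Read--Shockley law. We do not compute the leading coefficient as $\theta\to0$, and the point group of the crystal is not part of the model.

The proof rests on an idea used by Ginster and Acharya \cite[Proposition 5.3]{GA} in their study of rotation fields with constant Curl. By permuting three indices, as in the formula for the Christoffel symbols, they express the whole derivative of a rotation field through its Curl. We apply this computation to a field that is only close to $SO(n)$, and combine it with a truncation in the target. At each length scale $\rho\eps$ with $1\le\rho\lesssim1/\theta$, we smooth $\beta$ and truncate it at distance $1/\rho$ from a fixed rotation. The identity then shows that this scale must contribute an energy of order $\theta$. The contributions of different dyadic scales can be added, which produces the logarithm. No grouping of dislocations into balls is needed.

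The smoothing requires a Korn--Poincar\'e inequality modulo the lattice. We prove it by integrating along segments that miss the core, in the spirit of \cite{CCF}, and by the self-correction argument from linearity and low-degree testing \cite{BLR,RuSu}. The passage from the bounds to the $\Gamma$-limit follows the usual localization and blow-up methods \cite{DM,FM}.

The paper has the following structure. Section \ref{sec:not} fixes the notation. In Section \ref{sec:simple} we construct walls and prove compactness. Section \ref{sec:lattice} contains the inequality modulo the lattice, and Section \ref{sec:log} the logarithmic lower bound. The $\Gamma$-limit is identified in Section \ref{sec:gamma}.

\section{Notation}\label{sec:not}

Let $n\ge2$ and $p=\frac n{n-1}$. We fix a lattice $\LL\subseteq\R^n$ with basis $v_1,\dots,v_n$ and dual basis $k_1,\dots,k_n$, and write $|z|_\LL=\dist(z,\LL)$. We also fix a continuous function $W$ with
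\[
c\dist^2(F,SO(n))\le W(F)\le C\dist^2(F,SO(n))\qquad\text{for all }F\in\R^{n\times n}.
\]
Unless stated otherwise, constants depend only on $n$, $\LL$ and these bounds. The open $r$-neighborhood of a set $S$ is $B_r(S)$. We write $\tau_hf=f(\cdot+h)$ and $\Delta_h=\tau_h-1$. The Hardy--Littlewood maximal operator is $M$.

An \emph{$\eps$-configuration} in a bounded open set $U$ consists of a field $\beta\in L^2(U;\R^{n\times n})$, a closed set $S\subseteq\R^n$, and a map $u:U\setminus S\to\R^n/\eps\LL$ whose local lifts are in $H^1$ and have gradient $\beta$. Such a phase $u$ exists exactly if $\Curl\beta=0$ in $U\setminus S$ and all circulations of $\beta$ there lie in $\eps\LL$. We put $u=0$ on $S$. Suppressing $S$ and $u$ in the notation, we define
\[
E_\eps(\beta;U)=\frac1\eps\int_U W(\beta)+1_{B_\eps(S)}\,dx,\qquad
g=\dist(\beta,SO(n))+1_{B_\eps(S)} .
\]
Thus $E_\eps(\beta;U)$ is comparable to $\eps^{-1}\int_Ug^2$. Dilating by $1/r$ turns an $\eps$-configuration into an $\eps/r$-configuration and multiplies the energy by $r^{1-n}$. Convergence of configurations always means convergence of $\beta$ in $L^2$.

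The function $\phi(t)=t\log(e+1/t)$ is increasing and concave, hence subadditive. For $BV$ functions we use the notation and the standard results of \cite{AFP}. We set
\[
\mathcal P(U)=\Big\{R\in SBV(U;SO(n)):\ \nabla R=0,\ \int_{J_R}\phi(|R^+-R^-|)\,d\HH<\infty\Big\}.
\]
Given $R^\pm\in SO(n)$ and a unit vector $\nu$, let $R_\nu$ be the field that equals $R^\pm$ on $\{\pm x\cdot\nu>0\}$. Let $Q_\nu$ be an open unit cube centered at $0$ with a face normal to $\nu$. The surface tension is
\[
\Phi(R^-,R^+,\nu)=\inf\Big\{\liminf_{j\to\infty}E_{\eps_j}(\beta_j;Q_\nu):\ \eps_j\to0,\ \beta_j\to R_\nu\Big\}.
\]

Finally, we recall the rigidity estimate of Conti and Garroni \cite{CG}, proved for $n=2$ in \cite{MSZ}. If $B$ is a ball, $F\in L^1(B;\R^{n\times n})$ and $\Curl F$ is a finite measure, then there is $R\in SO(n)$ with
\begin{equation}\label{eq:CG}
\|F-R\|_{L^p(B)}\le C\big(\|\dist(F,SO(n))\|_{L^p(B)}+|\Curl F|(B)\big).
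\end{equation}
By scaling, $C$ does not depend on $B$.

\section{Walls of Dislocations and Compactness}\label{sec:simple}

We begin with the upper bound in \eqref{eq:RS}. The construction is that of Read and Shockley, with one family of dislocations for each basis vector of the lattice.

\begin{example}\label{ex:wall}
Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,-1]$, $\chi=1$ on $[1,\infty)$, $\chi(0)=\frac12$ and $\chi'(0)>0$. The map
\[
\vartheta(s,t)=\tfrac1{2\pi}\arg\big(1-\chi(t)+\chi(t)e^{2\pi\mathrm is}\big)\in\R/\Z
\]
equals $0$ for $t\le-1$ and $s$ for $t\ge1$. It is smooth outside $(\frac12+\Z)\times\{0\}$. For $|t|\le1$ its gradient is bounded by $C$ divided by the distance to this set.

Write $R^+-R^-=\sum_jv_j\otimes\xi_j$. Let $\xi_j'$ be the projection of $\xi_j$ onto $\nu^\perp$, and let $d_j=\eps/|\xi_j'|$. Define
\[
u(x)=R^-x+\sum_j\Big[(\xi_j\cdot\nu)(x\cdot\nu)_++\eps\,\vartheta\Big(\frac{\xi_j'\cdot x}{\eps},\frac{x\cdot\nu}{d_j}\Big)\Big]v_j ,
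\]
omitting $\vartheta$ when $\xi_j'=0$. The $j$-th term is singular on a family $\Gamma_j$ of parallel planes of codimension two with spacing $d_j$, and
\[
|\nabla u-R_\nu|\le C\sum_j\frac{\eps}{\dist(x,\Gamma_j)}\,1_{\{|x\cdot\nu|<d_j\}} .
\]
Let $S$ be the closed $\eps$-neighborhood of $\bigcup_j\Gamma_j$. Put $\beta=\nabla u$ outside $S$ and $\beta=R_\nu$ on $S$. Then $\beta\to R_\nu$ locally in $L^2$. The energy per unit area is at most
\[
C\sum_j\frac\eps{d_j}\log\Big(e+\frac{d_j}\eps\Big)=C\sum_j\phi(|\xi_j'|).
\]
Hence $\Phi(R^-,R^+,\nu)\le C\phi(|R^+-R^-|)$.
\end{example}

\begin{remark}
With $s\LL$ in place of $\LL$ and $s=|\log\theta|^{-1/2}$, the same construction costs only $C\theta|\log\theta|^{1/2}$. A proof of the lower bound must therefore use that Burgers vectors cannot be arbitrarily small.
\end{remark}

Next we show that configurations of bounded energy converge to rotation fields of bounded variation. The comparison of rotations on neighboring cubes is taken from \cite{LL17} and \cite[Proposition 5.1]{GA}.

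\begin{proposition}\label{prop:BV}
\begin{enumerate}[(i)]
\item For every $\eps$-configuration in a ball $B_{2r}$ with $r\ge\eps$ there is $R\in SO(n)$ such that
\[
\|\beta-R\|_{L^p(B_r)}\le C\|g\|_{L^p(B_{2r})}+\frac C\eps\int_{B_{2r}}g^2\,dx .
\]
\item Let $\Omega$ be bounded and open, and let $E_\eps(\beta_\eps;\Omega)$ be bounded along a sequence $\eps\to0$. Then, along a subsequence, $\eps^{-1}g_\eps^2\,dx$ converges weakly$^*$ in $\Omega$ to a finite measure $\mu$, and $\beta_\eps\to R$ in $L^2(\Omega)$. Moreover $R\in BV(\Omega;SO(n))$ and $|DR|\le C\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i) we may take $\eps=1$. Let $\tilde\beta$ be a mollification of $\beta$ with a kernel supported in $B_{1/4}$. We claim that for $x\in B_r$
\[
\|\beta-\tilde\beta\|_{L^p(B_{1/4}(x))}\le C\|g\|_{L^p(B_{1/2}(x))},\qquad
\int_{B_{1/4}(x)}|\Curl\tilde\beta|\le C\int_{B_{1/2}(x)}g^2 .
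\]
If $B_{1/2}(x)$ misses $S$, the first bound follows from \eqref{eq:CG} on this ball, and the Curl vanishes. Otherwise $g\ge1$ and $|\beta|\le Cg$ on $B_{1/2}(x)$, which gives both bounds. Now sum over a cover of bounded overlap and apply \eqref{eq:CG} to $\tilde\beta$.

For (ii), note that $g_\eps\to0$ in $L^2$. Let $U'\subset\subset U\subseteq\Omega$ be open, and cover $U'$ by a grid of cubes $q$ of small side $r$. Let $B^q$ be the ball of radius $2\sqrt n\,r$ concentric with $q$; it contains $q$ and its neighbors. By (i) and H\"older's inequality there are rotations $R_{\eps,q}$ with
\[
\limsup_{\eps\to0}\|\beta_\eps-R_{\eps,q}\|_{L^1(B^q)}\le Cr\,\mu(3B^q).
\]
For neighboring cubes this gives $\limsup_\eps r^{n-1}|R_{\eps,q}-R_{\eps,q'}|\le C\mu(3B^q\cup3B^{q'})$. The piecewise constant field $R_{\eps,r}$ with these values therefore satisfies
\[
\limsup_{\eps\to0}\|\beta_\eps-R_{\eps,r}\|_{L^1(U')}\le Cr\mu(U),\qquad
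\limsup_{\eps\to0}|DR_{\eps,r}|(U')\le C\mu(U).
\]
Hence $(\beta_\eps)$ is precompact in $L^1_{loc}$, and each limit $R$ obeys $|DR|(U)\le C\mu(U)$. Since $|\beta_\eps|\le\sqrt n+g_\eps$, the convergence holds in $L^2(\Omega)$.
\end{proof}

\section{Rigidity Modulo the Lattice}\label{sec:lattice}

In this section $\eps=1$ and a configuration in $U$ is fixed. A dislocation produces a strain of order $1/\rho$ at distance $\rho$. We show a converse: where the average of $g$ on a ball of radius $\rho$ is much smaller than $1/\rho$, the phase is close to one rigid motion modulo $\LL$. The ball may still contain many small loops or dipoles.

We first collect two elementary facts.

\begin{proposition}\label{prop:facts}
\begin{enumerate}[(i)]
\item Let $r\ge1$, $B_{3r}\subseteq U$ and $|h|\le r$. The set of $x\in B_r$ for which the segment $[x,x+h]$ meets $S$ has measure at most $Cr\int_{B_{3r}}g$. For almost every other $x\in B_r$,
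\[
\Delta_hu(x)=\int_0^1\beta(x+sh)h\,ds\pmod{\LL}.
\]
\item Let $\delta$ be sufficiently small and $m\ge0$. If a matrix $A$ satisfies $|Ah|_\LL\le m|h|+\delta$ for all $|h|\le r$, then $|A|\le C(m+\delta/r)$. If $\ell$ is affine and $\fint_{B_r}|\ell|_\LL\le\delta$, then $r|\nabla\ell|\le C\delta$, and $|\ell-v|\le C\delta$ on $B_{4r}$ for some $v\in\LL$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the segment meets $S$, then its extension by one unit at both ends has length at least $2$ in $B_1(S)$. Fubini's theorem gives the measure bound. The formula holds because Sobolev functions are absolutely continuous on almost every line.

For (ii), let $l$ be half the length of a shortest nonzero lattice vector, and let $s>0$ be the operator norm of $A$. Choose $h$ with $|Ah|=s|h|$ and $|h|=\min\{r,l/s\}$. Then $s|h|\le m|h|+\delta$. For $\delta\le l/2$ this yields $s\le2m+\delta/r$. In the last assertion, taking differences gives $|\nabla\ell\,h|_\LL\le C\delta$ for $|h|\le r/2$, and the first assertion applies.
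\end{proof}

For a number $N$ to be chosen below, define
\[
a_\rho(x)=\fint_{B_{N\rho}(x)}g+\rho^{-n}(\mathcal E+\mathcal E^p),\qquad\text{where }\mathcal E=\int_{B_{N\rho}(x)}g^2 .
\]

\begin{theorem}\label{thm:lattice}
There are $N\ge4$, $c_0\in(0,1)$ and $C$ with the following property. Let $\rho\ge1$, $B_{N\rho}(x)\subseteq U$ and $a:=a_\rho(x)\le c_0/\rho$. Then there is an affine map $\ell$ such that
\begin{gather}
\dist(\nabla\ell,SO(n))+\frac1\rho\fint_{B_\rho(x)}|u-\ell|_\LL\le Ca,\label{eq:lat1}\\
|\nabla\ell-H|\le C\fint_{B_\rho(x)}|\beta-H|+Ca\qquad\text{for all }H\in\R^{n\times n}.\label{eq:lat2}
\end{gather}
\end{theorem}

\begin{proof}
Let $x=0$ and $\delta=\rho a$. Since $g^p\le g+g^2$, Proposition \ref{prop:BV}(i) provides a rotation $R$ with
\begin{equation}\label{eq:R}
\fint_{B_{N\rho/2}}|\beta-R|^p\le Ca .
\end{equation}
Put $\psi(y)=u(\rho R^Ty)-\rho y$, which takes values in $\R^n/\LL$, and $\psi_j=k_j\cdot\psi$, which takes values in $\R/\Z$. Below we use a bounded number of translations, whose lengths are bounded in terms of $n$ and $\LL$. We choose $N$ so large that all points stay in $B_{N/8}$. For a function $f$ with values in one of these tori, $f\approx0$ means that its distance to $0$ has $L^1$-norm at most $C\delta$ on the balls in question, uniformly in the translations.

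\emph{Step 1: finite differences.} Let $\mathcal K$ consist of the vectors $k_i$ and $k_i+k_j$, $i\ne j$. If $Q$ is a rotation nearest to $\beta$, then
\[
k\cdot(Q-R)R^Tk=-\tfrac12|(Q-R)R^Tk|^2,\qquad |Q-R|^2\le C|\beta-R|^p .
\]
Hence $|k\cdot(\beta-R)R^Tk|\le C(g+|\beta-R|^p)$ for $k\in\mathcal K$. By Proposition \ref{prop:facts}(i) and \eqref{eq:R},
\begin{equation}\label{eq:dir}
\Delta_{tk}(k\cdot\psi)\approx0\qquad\text{for }k\in\mathcal K .
\end{equation}
Take $k=k_i+k_j$ and apply $\Delta_{sk_j}$. Since $\Delta_{sk_j}\psi_j\approx0$ and $\Delta_{tk_i}\psi_i\approx0$, we obtain $\Delta_{sk_j}\Delta_{tk_j}\psi_i\approx0$.

Every $\Delta_h$ is a sum of translates of operators $\Delta_{s_jk_j}$. A product of $n$ such operators contains either the direction $k_i$ or some other direction twice. Consequently,
\begin{equation}\label{eq:high}
\Delta_{h_1}\cdots\Delta_{h_n}\psi\approx0\qquad\text{for all }h_1,\dots,h_n\in B_1 .
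\end{equation}

\emph{Step 2: a continuous replacement for $\psi$.} Let $\bh=(h_1,\dots,h_n)$ consist of independent random vectors with a fixed smooth density supported in $B_1$. Set
\[
P_\bh=1-\prod_{i=1}^n(1-\tau_{h_i}).
\]
This is an integer combination of translations by nonempty sums of the $h_i$, and each such sum has a bounded density. Therefore, if $f\approx0$, the expected distance of $P_\bh f(y)$ to $0$ is at most $C\delta$ for \emph{every} $y$.

By \eqref{eq:high} we have $(1-P_\bh)\psi\approx0$. For an independent copy $\bh'$ of $\bh$,
\[
P_\bh-P_{\bh'}=P_\bh(1-P_{\bh'})-P_{\bh'}(1-P_\bh).
\]
It follows that $\EE|P_\bh\psi(y)-P_{\bh'}\psi(y)|_\LL\le C\delta$ for every $y$. So the functions
\[
m_j(y)=\EE\exp\big(2\pi\mathrm i\,P_\bh\psi_j(y)\big)
\]
satisfy $\EE|\exp(2\pi\mathrm iP_\bh\psi_j)-m_j|\le C\delta$, and $|m_j|\ge\frac12$ if $c_0$ is small. They are continuous, because translations are continuous in $L^1$. Thus $m_j=|m_j|e^{2\pi\mathrm i\Psi_j}$ with continuous real functions $\Psi_j$. The $\R^n$-valued map $\Psi=\sum_j\Psi_jv_j$ satisfies
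\begin{equation}\label{eq:corr}
\EE|\Psi(y)-P_\bh\psi(y)|_\LL\le C\delta\qquad\text{for every }y .
\end{equation}
In particular, $\Psi-\psi\approx0$.

\emph{Step 3: passing to real values.} The operators in \eqref{eq:dir} and \eqref{eq:high} commute with $P_\bh$. By \eqref{eq:corr}, the quantities $\Delta_{tk}(k\cdot\Psi)(y)$ and $\Delta_{h_1}\cdots\Delta_{h_n}\Psi(y)$ are therefore within $C\delta$ of $\Z$ and of $\LL$, respectively, at every $y$. They depend continuously on the increments and vanish when the increments are zero. For small $c_0$ we conclude that
\[
|\Delta_{tk}(k\cdot\Psi)|+|\Delta_{h_1}\cdots\Delta_{h_n}\Psi|\le C\delta\qquad\text{everywhere}.
\]
The map $\tilde\Psi=\EE P_\bh\Psi$ has the form $\Psi*\kappa$ with a fixed kernel $\kappa\in C_c^\infty$, and $|\tilde\Psi-\Psi|\le C\delta$. On each line parallel to $k\in\mathcal K$, the derivative $\partial_k\kappa$ has integral zero, while $k\cdot\Psi$ oscillates by at most $C\delta$. Hence $|k\cdot\nabla\tilde\Psi\,k|\le C\delta$.

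The matrices $k\otimes k$, $k\in\mathcal K$, span the symmetric matrices, so $|(\nabla\tilde\Psi)_{sym}|\le C\delta$. By the inequalities of Korn and Poincar\'e, $\tilde\Psi$ is within $C\delta$ of a map $y\mapsto\rho Zy+b$ in $L^1(B_1)$, with $Z$ skew-symmetric. Therefore $\ell(z)=(Id+Z)Rz+b$ satisfies $\fint_{B_\rho}|u-\ell|_\LL\le C\delta$.

\emph{Step 4: the gradient of $\ell$.} For $|h|\le\rho/2$, we average $\Delta_h(u-\ell)$ over $B_{\rho/2}$ and use Proposition \ref{prop:facts}(i). This gives
\[
|(\nabla\ell-H)h|_\LL\le C|h|\fint_{B_\rho}|\beta-H|+C\delta .
\]
Now \eqref{eq:lat2} follows from Proposition \ref{prop:facts}(ii). With $H=R$ and \eqref{eq:R} we get $|Z|\le Ca^{1/p}$. As $p\le2$, it follows that $\dist(\nabla\ell,SO(n))\le C|Z|^2\le Ca$.
\end{proof}

\section{Every Scale Below the Dislocation Spacing Costs Energy}\label{sec:log}

We now prove the lower bound in \eqref{eq:RS}. Let us first recall the identity behind it. For a smooth matrix field $F$ put $\Xi=F^TF-Id$. Adding the derivatives of $\Xi$ with permuted indices gives
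\begin{equation}\label{eq:Koszul}
2(F^T\partial_iF)_{lm}=\partial_i\Xi_{lm}+\partial_m\Xi_{li}-\partial_l\Xi_{im}+\mathcal C_{ilm},
\end{equation}
where $\mathcal C$ is bilinear in $F$ and $\Curl F$. If $\Xi=0$, this is the formula of \cite[Proposition 5.3]{GA} for the derivative of a rotation field. If $\Curl F=0$, it says that $\nabla F$ is a divergence of terms of the size of the strain, up to quadratic errors. We will arrange for the second situation outside a set whose size is controlled by the energy.

\subsection{The Estimate for a Single Configuration}

Let $\eps=1$, and let $\rho,t$ range over $\{1,2,4,\dots,2^m\}$. We fix a configuration in $U$, extend $g$ by zero, and put $\mathcal E=\int g^2$. All pointwise statements concern points of a compact set $K\subseteq U$ with $\dist(K,\partial U)>4N2^m$. No constant will depend on $m$.

For each $\rho$ take a cubic grid of points $x_j$ with spacing a fixed small multiple of $\rho$. Take also a smooth partition of unity $\chi_j$, supported in $B_{\rho/4}(x_j)$, with $\rho|\nabla\chi_j|+\rho^2|\nabla^2\chi_j|\le C$. We call $x_j$ \emph{good} if Theorem \ref{thm:lattice} applies at $x_j$, and denote the corresponding affine map by $\ell_j$. Otherwise $x_j$ is \emph{bad}. Let $G_\rho$ be the set of points at distance more than $\rho/2$ from the bad points, and define
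\[
\alpha_\rho(x)=\min\Big\{\frac1\rho,\ \max_{|x_j-x|\le2\rho}a_\rho(x_j)\Big\}.
\]

Let $x\in G_\rho$. All $\ell_j$ with $|x_j-x|<\rho/2$ approximate $u$ on $B_{\rho/2}(x)$. We decrease $c_0$ if necessary and use Proposition \ref{prop:facts}(ii). After adding lattice vectors, these maps then differ by at most $C\rho\alpha_\rho(x)$ on $B_\rho(x)$, and by much less than the lattice spacing. The lattice vectors are unique up to a common one. Hence
\[
F_\rho=\nabla\sum_j\chi_j\ell_j
\]
is a well-defined, smooth and curl-free field on $G_\rho$. It takes values in a small neighborhood of $SO(n)$, and $|F_\rho-\nabla\ell_j|\le C\alpha_\rho$ for these $j$. Theorem \ref{thm:lattice} and Proposition \ref{prop:facts}(ii) give
\begin{gather}
\dist(F_\rho,SO(n))+\rho|\nabla F_\rho|\le C\alpha_\rho\quad\text{on }G_\rho,\label{eq:F1}\\
|F_\rho(x)-\beta(x)|\le C\fint_{B_{2\rho}(x)}|\beta-\beta(x)|+C\alpha_\rho(x)\quad\text{on }G_\rho,\label{eq:F2}\\
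|F_\rho-F_{2\rho}|\le C(\alpha_\rho+\alpha_{2\rho})\quad\text{on }G_\rho\cap G_{2\rho}.\label{eq:F3}
\end{gather}
Let $\eta_\rho$ be a $1/\rho$-Lipschitz function with values in $[0,1]$. We require that it vanishes within distance $\rho$ of the bad points and equals $1$ at distance at least $2\rho$ from them.

Next we introduce the truncations. Fix a smooth function $\omega:\R^{n\times n}\to[0,1]$ with $\omega(F)=1$ for $|F|\le1$ and $\omega(F)=0$ for $|F|\ge2$. For a given $R_0\in SO(n)$ set
\[
T_\rho(F)=\omega(\rho(F-R_0))\,(F-R_0),\qquad A_\rho=\{x\in G_\rho:\ 1\le\rho|F_\rho(x)-R_0|\le2\}.
\]
Finally, let $\mathcal E_t(x)=\int_{B_{2Nt}(x)}g^2$ and $\gamma_t=t^{-n}(\mathcal E_t+\mathcal E_t^p)$. With a small constant $c_1$, define
\[
X_\rho=\Big\{Mg+\sum_{t\le\rho}\gamma_t>\frac{c_1}\rho\Big\}.
\]

\begin{proposition}\label{prop:sum}
If $c_1$ is small enough, the following statements hold.
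\begin{enumerate}[(i)]
\item If $x\notin X_\rho$ and $t\le\rho$, then $\alpha_t(x)\le Cc_1/\rho$, $x\in G_t$ and $\eta_t(x)=1$.
\item $\sum_\rho\rho^{-2}|X_\rho|\le C\mathcal E$, and $\int_K\alpha_\rho^2\le C\mathcal E$ for each $\rho$.
\item $\sum_\rho\int_{K\cap A_\rho\setminus X_\rho}\alpha_\rho^2\le C\mathcal E$.
\item For all $\zeta_\rho\in C^1$ supported in $K$ with $|\zeta_\rho|\le1$, and each $i\in\{1,\dots,n\}$,
\[
\sum_\rho\Big|\int\eta_\rho\,T_\rho(F_\rho)\,\partial_i\zeta_\rho\,dx\Big|\le C\mathcal E+C\mathcal E^{1/2}\sum_\rho\|\nabla\zeta_\rho\|_{L^2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $|x_j-x|\le2t$, then $a_t(x_j)\le C(Mg(x)+\gamma_t(x))$. This proves (i). It also gives
\begin{equation}\label{eq:alpha}
\alpha_\rho^2\le C(Mg)^2+C\rho^{-1}\min\{\gamma_\rho,1/\rho\}.
\end{equation}
We have $\int\mathcal E_t\le Ct^n\mathcal E$ and $\min\{t^{-n}\mathcal E_t^p,1/\rho\}\le t^{1-n}\mathcal E_t\,\rho^{-1/n}$. Therefore
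\begin{equation}\label{eq:gamma}
\sum_{t\le\rho}\int\min\{\gamma_t,1/\rho\}\le C\sum_{t\le\rho}\big(1+t\rho^{-1/n}\big)\mathcal E\le C\rho^{1-1/n}\mathcal E .
\end{equation}
By Chebyshev's inequality,
\[
|X_\rho|\le|\{Mg>c_1/(2\rho)\}|+C\rho^{2-1/n}\mathcal E .
\]
As $\rho$ is dyadic, $\sum_\rho\rho^{-2}1_{\{Mg>c_1/(2\rho)\}}\le C(Mg)^2$. Now (ii) follows from $\int(Mg)^2\le C\mathcal E$, \eqref{eq:alpha} and \eqref{eq:gamma}.

For (iii) we show that each point lies in at most two of the sets $A_\rho\setminus X_\rho$. Suppose that $x\in A_t\cap A_\rho\setminus X_\rho$ with $4t\le\rho$. The definition of these sets gives $|F_t(x)-F_\rho(x)|\ge1/t-2/\rho\ge1/(2t)$. On the other hand, (i) and \eqref{eq:F3} yield
\[
|F_t(x)-F_\rho(x)|\le\frac{Cc_1}\rho\log_2\frac\rho t\le\frac{Cc_1}t .
\]
This is impossible for small $c_1$. Thus (iii) follows from \eqref{eq:alpha} and \eqref{eq:gamma}.

For (iv) we apply \eqref{eq:Koszul} to $F=F_\rho$, for which $\mathcal C=0$ and $|\Xi|\le C\alpha_\rho$. By the chain rule, $\partial_i[T_\rho(F_\rho)]$ is a linear combination of first derivatives of $\Xi$. The coefficients are products of entries of $DT_\rho(F_\rho)$ and $F_\rho^{-1}$. They are bounded, and their gradients are bounded by $C(1+\rho1_{A_\rho})|\nabla F_\rho|$. Moving the derivatives off $\Xi$ and using \eqref{eq:F1}, we find on $G_\rho$
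\[
\partial_i[T_\rho(F_\rho)]=\operatorname{div}Y+h,\qquad |Y|\le C\alpha_\rho,\qquad |h|\le C\alpha_\rho^2\big(\rho^{-1}+1_{A_\rho}\big).
\]
We test this equation with $\eta_\rho\zeta_\rho$. We have $|T_\rho|+\alpha_\rho\le3/\rho$, and $|\nabla\eta_\rho|\le\rho^{-1}1_{X_\rho}$ almost everywhere in $K$ by (i). Hence
\[
\Big|\int\eta_\rho T_\rho(F_\rho)\partial_i\zeta_\rho\Big|\le C\int\alpha_\rho|\nabla\zeta_\rho|+C\int_K\Big(\frac{1_{X_\rho}}{\rho^2}+\frac{\alpha_\rho^2}\rho+\alpha_\rho^2\,1_{A_\rho\setminus X_\rho}\Big).
\]
Summing over $\rho$ and using (ii) and (iii) proves (iv).
\end{proof}

\subsection{The Estimate in the Limit}

We can now improve the bound $|DR|\le C\mu$ by a logarithm.

\begin{theorem}\label{thm:log}
Let $R$ and $\mu$ be as in Proposition \ref{prop:BV}(ii). Then $R\in\mathcal P(\Omega)$, and for every Borel set $A\subseteq\Omega$
\[
\int_{J_R\cap A}\phi(|R^+-R^-|)\,d\HH\le C\mu(A).
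\]
In particular, \eqref{eq:RS} holds.
\end{theorem}

\begin{proof}
Fix $m$, $R_0$, and an open set $U\subset\subset\Omega$ with $\mu(\partial U)=0$. Let $\zeta_\rho\in C^1_c(U)$ satisfy $|\zeta_\rho|\le1$. We dilate by $1/\eps$, apply Proposition \ref{prop:sum}, and scale back. In the original variables, the right-hand side of (iv) converges to $C\mu(U)$, since its second term is of order $\sqrt\eps$.

By (ii), the set $X_\rho$ now has measure at most $C\rho^2\eps$, and $\alpha_\rho\to0$ in $L^2_{loc}(U)$. Since $\beta_\eps\to R$ strongly, \eqref{eq:F2} shows that $\eta_\rho T_\rho(F_\rho)\to T_\rho(R)$ in $L^1_{loc}(U)$. The test functions can be chosen independently for each $\rho$. Taking suprema, component by component, and letting $m\to\infty$, we obtain
\begin{equation}\label{eq:key}
\sum_{\rho\in\{1,2,4,\dots\}}\big|D[T_\rho(R)]\big|\le C\mu .
\end{equation}
This holds first on the sets $U$, and then on all Borel sets by regularity. The constant does not depend on $R_0$.

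Let $\tilde DR$ be the diffuse part of $DR$, and let $\tilde R$ be the precise representative. On the set $\{|\tilde R-R_0|<2^{-m}\}$, the chain rule shows that the diffuse part of $D[T_\rho(R)]$ equals $\tilde DR$ for all $\rho\le2^m$. So $(m+1)|\tilde DR|\le C\mu$ on this set. Finitely many such sets carry $\tilde DR$, and the inequality therefore holds in all of $\Omega$. As $m$ is arbitrary, $\tilde DR=0$.

Put $\theta=|R^+-R^-|$ on $J_R$. We split $J_R$ into countably many Borel sets, on each of which $|R^--R_0|<\theta$ for a single $R_0$. There the jump of $T_\rho(R)$ has size $\theta$ for all $\rho\le1/(2\theta)$. By \eqref{eq:key}, the measure $\theta\log_+(1/(2\theta))\,\HH$ on $J_R$ is bounded by $C\mu$. Together with $|DR|\le C\mu$ this proves the estimate. Applying it to sequences that converge to $R_\nu$ gives the lower bound in \eqref{eq:RS}. The upper bound is Example \ref{ex:wall}.
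\end{proof}

As a first consequence we obtain the analogue of the estimate of \cite{LL16}.

\begin{corollary}
Let $I_\eps$ be the infimum of $E_\eps(\beta;Q_\nu)$ over all configurations with $\beta=R^\pm$ on $\{\pm x\cdot\nu>1/4\}$, and let $\theta=|R^+-R^-|$. Then
\[
c\,\phi(\theta)\le\liminf_{\eps\to0}I_\eps\le\limsup_{\eps\to0}I_\eps\le C\phi(\theta).
\]
\end{corollary}

\begin{proof}
The upper bound follows from Example \ref{ex:wall}. Any limit $R\in\mathcal P(Q_\nu)$ of almost minimizers passes from $R^-$ to $R^+$ by jumps, on almost every line parallel to $\nu$. Since $\phi$ is increasing and subadditive, Theorem \ref{thm:log} gives the lower bound.
\end{proof}

\section{The Sharp-Interface Limit}\label{sec:gamma}

It remains to identify the $\Gamma$-limit. Throughout this section $\eps\to0$ along an arbitrary fixed sequence. We first show that two nearby configurations can be joined at negligible cost, even if their phases are unrelated.

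\begin{proposition}\label{prop:glue}
Let $U_0\subset\subset U$ and $V$ be bounded open sets. Let $\beta'_\eps$ and $\beta''_\eps$ be configurations of bounded energy in $U$ and $V$, respectively, with $\|\beta'_\eps-\beta''_\eps\|_{L^2(U\cap V)}\to0$. Then there are configurations $\beta_\eps$ in $U_0\cup V$ with
\[
E_\eps(\beta_\eps;U_0\cup V)\le E_\eps(\beta'_\eps;U)+E_\eps(\beta''_\eps;V)+o(1).
\]
Their strains, cores and phases agree with those of $\beta'_\eps$ in $U_0$, and with those of $\beta''_\eps$ outside a fixed compact subset of $U$. Moreover $\|\beta_\eps-\beta''_\eps\|_{L^2(V)}\to0$.
\end{proposition}

\begin{proof}
Here constants may depend on the sets and on the energy bounds. Let $d=\dist(\cdot,U_0)$, $3\tau=\dist(U_0,\partial U)$ and $D=V\cap\{0<d<3\tau\}$. Fix $h\ge2$ and divide $\R^n$ into cubes of side $h^2\eps$. We call a cube regular if its closure lies in $U\cap V$ and misses both cores $S'$ and $S''$. In each regular cube, $u'-u''$ has a lift $w\in H^1$ whose mean is bounded by $C\eps$. By Poincar\'e's inequality, summed over the regular cubes,
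\[
\eps^{-2}\int|w|^2\le C+Ch^4\|\beta'_\eps-\beta''_\eps\|_{L^2(U\cap V)}^2=C+o(1).
\]
We set $w=0$ elsewhere.

Let $Z$ be the union of all faces and of all closed irregular cubes. An irregular cube either lies next to $\partial(U\cap V)$, or contains a part of $B_\eps(S'\cup S'')\cap U\cap V$ of volume at least $c\eps^n$. Thus $|B_\eps(Z)\cap D|\le Ch^{-2}+o(1)$.

For $t\in(\tau,2\tau)$ let $L_t=\{t\le d\le t+h\eps\}$. Let $\chi$ equal $1$ on $\{d\le t\}$ and $0$ on $\{d\ge t+h\eps\}$, and be affine in $d$ on $L_t$. We use the first configuration on $\{d<t\}$ and the second on $\{d>t+h\eps\}$. On $L_t\setminus Z$ we put $u=u''+\chi w$ and $\beta_\eps=\nabla u$. On $L_t\cap Z$ we put $\beta_\eps=\beta_\eps''$. With the core
\[
S=(S'\cap\{d\le t\})\cup(S''\cap\{d\ge t+h\eps\})\cup(Z\cap L_t),
\]
this is a configuration. Its additional energy is at most $C/\eps$ times the integral of
\[
\Gamma=(g')^2+(g'')^2+|\beta'_\eps-\beta''_\eps|^2+\frac{|w|^2}{h^2\eps^2}+1_{B_\eps(Z)}
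\]
over $D\cap\{t-\eps<d<t+(h+1)\eps\}$. The function $\Gamma$ does not depend on $t$, and $\int_D\Gamma\le Ch^{-2}+o(1)$. Averaging over $t$, we find a layer for which the additional energy is at most $C/h+o(1)$. The same bound shows that the integral of $|\beta_\eps-\beta''_\eps|^2$ over this layer tends to zero. We conclude by letting $h\to\infty$ sufficiently slowly.
\end{proof}

Define the upper $\Gamma$-limit
\[
\overline E(R;U)=\inf\Big\{\limsup_{\eps\to0}E_\eps(\beta_\eps;U):\ \beta_\eps\to R\text{ in }L^2(U)\Big\}.
\]
It is lower semicontinuous in $R$. By induction, Proposition \ref{prop:glue} gives
\begin{equation}\label{eq:sub}
\overline E(R;V)\le\sum_{i=1}^l\overline E(R;U_i)\qquad\text{whenever }V\subset\subset U_1\cup\dots\cup U_l .
\end{equation}

\begin{proposition}\label{prop:upper}
\begin{enumerate}[(i)]
\item For every bounded open set $U$,
\[
\overline E(R_\nu;U)\le\Phi(R^-,R^+,\nu)\,\HH(\overline U\cap\nu^\perp).
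\]
\item $\Phi$ is lower semicontinuous and does not depend on the choice of $Q_\nu$.
\item If $V\subset\subset U$ and $R\in\mathcal P(U)$, then $\overline E(R;V)\le C\int_{J_R\cap U}\phi(|R^+-R^-|)\,d\HH$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), take $\eps_j\to0$ and $\beta_j\to R_\nu$ with $E_{\eps_j}(\beta_j;Q_\nu)\to\Phi$. For $c^\pm\in\R^n$ consider the reference configuration with strain $R_\nu$, core $\nu^\perp$ and phase $R^\pm x+c^\pm$. Its energy in $V=Q_\nu\setminus(1-2\tau)\overline{Q_\nu}$ is at most $C\tau$. We join it to $\beta_j$ by Proposition \ref{prop:glue}, with $U_0=(1-\tau)Q_\nu$ and $U=Q_\nu$. The constants $c^\pm$ may depend on $j$ in an arbitrary way. Hence there is one large $j$ such that, for all $c^\pm$, some $\eps_j$-configuration in $Q_\nu$ has energy at most $\Phi+C\tau$ and agrees with the reference configuration in an $\eps_j$-neighborhood of $\partial Q_\nu$.

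Given $\eps$, let $r=\eps/\eps_j$ and tile $\{|x\cdot\nu|<r/2\}$ with cubes $z+rQ_\nu$, $z\in\nu^\perp$. In each cube we insert the rescaled configuration with $c^\pm=R^\pm z/r$. Outside the cubes we use the phase $R^\pm x$. The pieces fit together, and the strains converge to $R_\nu$. The limiting energy in $U$ is at most $(\Phi+C\tau)\HH(\overline U\cap\nu^\perp)$. Now let $\tau\to0$.

By definition, $\Phi(R^-,R^+,\nu)\le\overline E(R_\nu;Q_\nu)$. Hence (ii) follows from (i) and the lower semicontinuity of $\overline E$.

For (iii), suppose first that $R$ is constant on the cubes of a grid. We cover $\overline V$ by the interiors of the unions of two adjacent closed cubes, and by a $\tau$-neighborhood of the $(n-2)$-dimensional faces. In the latter set we take all faces as the core, at a cost that tends to zero with $\tau$. By \eqref{eq:sub}, (i) and \eqref{eq:RS}, $\overline E(R;V)$ is bounded by $C$ times the integral of $\phi(|R^+-R^-|)$ over the faces near $\overline V$.

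For general $R$, let $R_{s,z}$ take the value $R(y)$ on the cube of side $s$ centered at $y\in z+s\Z^n$. Choose $V\subset\subset V'\subset\subset U$. The function $R$ varies only by jumps on almost every line, so for small $s$
\[
\frac1s\int_{V'}\phi(|R(x+se_i)-R(x)|)\,dx\le\int_{J_R\cap U}\phi(|R^+-R^-|)\,d\HH .
\]
Thus the surface integral of $R_{s,z}$ near $\overline V$ has the required bound on average over $z\in[0,s)^n$. Also $\|R_{s,z}-R\|_{L^2(V)}\to0$ on average as $s\to0$. We choose $z$ so that both hold up to a constant factor, and conclude by lower semicontinuity.
\end{proof}

Combining these results with Theorem \ref{thm:log}, we arrive at our main result.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\Omega\subseteq\R^n$ be a bounded Lipschitz domain. Every sequence of configurations with $\eps\to0$ and bounded energy has a subsequence that converges in $L^2(\Omega)$ to an element of $\mathcal P(\Omega)$. The energies $E_\eps(\cdot\,;\Omega)$ $\Gamma$-converge to
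\[
E_0(R)=\begin{cases}\displaystyle\int_{J_R}\Phi(R^-,R^+,\nu)\,d\HH&\text{if }R\in\mathcal P(\Omega),\\[1ex] +\infty&\text{otherwise},\end{cases}
\]
and $\Phi$ satisfies the Read--Shockley bounds \eqref{eq:RS}.
\end{theorem}

\begin{proof}
Compactness and \eqref{eq:RS} were shown in Proposition \ref{prop:BV} and Theorem \ref{thm:log}. For $R\in\mathcal P(\Omega)$ let $\lambda$ be the finite measure $\phi(|R^+-R^-|)\,\HH$ on $J_R$. For $x\in J_R$ write $\Phi(x)=\Phi(R^-(x),R^+(x),\nu(x))$. Let $R_x$ be the two-valued field with these data and with its interface through $x$. Differentiation and covering with the cubes $x+rQ_{\nu(x)}$ are justified by Morse's covering theorem \cite{FL}.

\emph{Lower bound.} Let $\beta_\eps\to R$. Passing to a subsequence, we may assume that the energies converge to their finite lower limit, and that the energy measures converge weakly$^*$ to a measure $\mu'$. Let $x\in J_R$. For all but countably many small $r$, the number $r^{1-n}\mu'(x+rQ_{\nu(x)})$ is the limit of the energies of the rescaled configurations in $Q_{\nu(x)}$. The rescalings of $R$ about $x$ converge to $R_{\nu(x)}$ as $r\to0$. A diagonal argument and the definition of $\Phi$ give
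\[
\liminf_{r\to0}r^{1-n}\mu'(x+rQ_{\nu(x)})\ge\Phi(x)
\]
along these radii. Differentiating with respect to $\lambda$, we obtain $\mu'(\Omega)\ge E_0(R)$.

\emph{Upper bound.} Fix $\eta>0$. By reflection in a bi-Lipschitz collar of $\partial\Omega$, we extend $R$ to an element of $\mathcal P(\Omega')$, where $\Omega\subset\subset\Omega'$ and $\lambda(\Omega'\setminus\Omega)\le\eta$. For $\lambda$-almost every $x\in\Omega$ there are arbitrarily small cubes $Q=x+rQ_{\nu(x)}\subset\subset\Omega$ such that $\lambda(\partial Q)=0$ and
\begin{gather*}
\Phi(x)r^{n-1}\le\int_{J_R\cap Q}\Phi\,d\HH+\eta\lambda(Q),\\
\int_Q|R-R_x|\,dy+\int_{\partial Q}\phi(|R-R_x|)\,d\HH\le\eta\lambda(Q).
\end{gather*}
The first line holds at Lebesgue points of the densities on $J_R$. The second follows from the convergence of the rescalings, Fubini's theorem in $r$, and Jensen's inequality.

We choose finitely many such cubes $Q_j$, with centers $x_j$ and disjoint closures, so that $\lambda(\Omega\setminus\bigcup_jQ_j)\le\eta$. Let $R'=R_{x_j}$ in $Q_j$ and $R'=R$ elsewhere. Let $\lambda'$ be the measure associated with $R'$. Then
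\[
\|R'-R\|_{L^1(\Omega)}\le\eta\lambda(\Omega),\qquad
\lambda'\Big(\Omega'\setminus\bigcup_jQ_j\Big)\le\eta\,(2+\lambda(\Omega)).
\]
Let $O_\tau$ be the open set obtained from $\Omega'$ by removing the concentric closed cubes $(1-\tau)\overline{Q_j}$. The cubes $Q_j$ and a compactly contained open subset of $O_\tau$ cover $\overline\Omega$. By \eqref{eq:sub} and Proposition \ref{prop:upper}(i) and (iii),
\[
\overline E(R';\Omega)\le E_0(R)+\eta\lambda(\Omega)+C\lambda'(O_\tau).
\]
We let $\tau\to0$ and then $\eta\to0$. Since rotation fields are bounded, $R'\to R$ in $L^2(\Omega)$. Lower semicontinuity yields $\overline E(R;\Omega)\le E_0(R)$. As the sequence $\eps\to0$ was arbitrary, this completes the proof.
\end{proof}

\end{document}
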